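\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Symmetric exclusion as a random environment:\\
diffusive limits without separation of time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a nearest-neighbour random walk on $\Z$ whose jump rates are local functions of an autonomous simple symmetric exclusion process. The rates are invariant under reflection, so the walk has zero speed and never outruns the slow modes of its environment. We assume that the exclusion is fast or that the coupling is weak, with all parameters fixed independently of the scale. Out of equilibrium, we prove a quenched scaling limit towards a diffusion whose drift is proportional to the density gradient, and we derive a stochastic hydrodynamic equation for the exclusion as seen by the walk. We also construct the invariant measures of the latter process and prove a local replacement lemma for them. The proof is a renormalization argument that uses no martingale or reversibility property of the walk.
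\end{abstract}

\section{Introduction}

\subsection{Model and motivation}

Let $\Omega=\{0,1\}^\Z$. For $\eta\in\Omega$, write $\eta^{z,z+1}$ for the configuration with the values at $z$ and $z+1$ exchanged, and set $(\theta^x\eta)(z)=\eta(x+z)$ and $\check\eta(z)=\eta(-z)$. We consider the Markov process $\{(\eta_t,x_t);t\ge0\}$ with $x_0=0$ and generator
\begin{equation}\label{gen}
Lf(\eta,x)=\gamma\sum_{z\in\Z}\big[f(\eta^{z,z+1},x)-f(\eta,x)\big]
+\sum_{y=\pm1}c_y(\theta^x\eta)\big[f(\eta,x+y)-f(\eta,x)\big].
\end{equation}
Thus $\eta_t$ is the simple symmetric exclusion process with rate $\gamma$, and $x_t$ is a random walk driven by it. The rates $c_{\pm1}$ depend on the sites in $[-r_0,r_0]$ and take values in $[\kappa^{-1},\kappa]$. After a change of the time unit we may take $\gamma\ge1$. We assume the reflection symmetry
\begin{equation}\label{sym}
c_{-1}(\eta)=c_{+1}(\check\eta).
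\end{equation}
A basic example is $c_{\pm1}(\eta)=1+\lambda\eta(\pm1)$, a walk attracted by the particles. The law of the walk given the whole trajectory of the environment is called its \emph{quenched} law.

Walks on the exclusion process were introduced in \cite{AHR} as a test case for environments that mix slowly and non-uniformly. Correlations decay like $t^{-1/2}$, so results for rapidly mixing environments such as \cite{BK09,DKL} do not apply. Two ways around this difficulty have been developed.

The first is to slow the walk down. Avena, Franco, Jara and V\"ollering \cite{AFJV} let the exclusion jump $n$ times faster than the walk, where $n$ is the scaling parameter. The Bernoulli measures are then almost invariant for the environment seen by the walk, and the entropy method yields a hydrodynamic limit. Large deviations and fluctuations in this scaling were obtained in \cite{AJV,JM1}. As is stressed in \cite{AFJV}, the invariant measures are unknown, and the method does not reach the model with fixed rates.

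The second is to use ballisticity. A walk with non-zero speed keeps meeting new particles, which leads to a renewal structure. This gives annealed central limit theorems \cite{ASV,HS,HKT}. For the model of \cite{AHR}, they hold at all densities but one \cite{CKR}.

At zero speed neither mechanism is available. To our knowledge, the only central limit theorems in this case concern special rates. For conductances \cite{A,Bi} the Bernoulli measures are invariant, and for balanced rates \cite{MPX} the walk is a martingale. The example above belongs to neither class.

In this paper we treat all rates satisfying \eqref{sym}, under the single further condition
\begin{equation}\label{small}
\max c_{+1}-\min c_{+1}\le\delta_0\,\gamma ,
\end{equation}
where $\delta_0>0$ is a constant. It allows rates of arbitrary strength on an exclusion of large but fixed speed, and weakly varying rates on an exclusion of any speed.

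Our method belongs to the renormalization approach of Bricmont and Kupiainen \cite{BK91,BK09}. Comparing quenched kernels on regular test functions, and tolerating a bounded number of defects at each step, are ideas from Sznitman and Zeitouni \cite{SZ}. Those works rely on independence or exponential mixing. Here that role is played by the following observation: a functional of the exclusion that is odd under reflection does not see the conserved density, and its space-time averages concentrate as if the environment had finite range.

\subsection{The environment as seen by the walker}

The process $\xi_t=\theta^{x_t}\eta_t$ is Markov, with generator
\[
\mathcal Lf(\xi)=\gamma\sum_{z\in\Z}\big[f(\xi^{z,z+1})-f(\xi)\big]+\sum_{y=\pm1}c_y(\xi)\big[f(\theta^y\xi)-f(\xi)\big].
\]
Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$, and let $\PP_\rho$ be the law of the process with $\eta_0\sim\nu_\rho$. In general $\nu_\rho$ is not invariant for $\xi_t$. The two parts of $\mathcal L$ run on the same time scale, so the bias that the walk creates in its neighbourhood persists in the limit.

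\subsection{Main results: scaling limits}

Fix a compact interval $I\subset(0,1)$. We prove that there is $\delta_0=\delta_0(\kappa,r_0,I)>0$ such that \eqref{sym} and \eqref{small} imply the three theorems below.

Let $u_0:\R\to I$ have three bounded continuous derivatives, and let $u$ solve $\partial_tu=\gamma\,\partial_x^2u$ with $u(0,\cdot)=u_0$. Start the exclusion from the product measure with marginals $u_0(z/n)$, and set $x^n_t=n^{-1}x_{tn^2}$.

\begin{theorem}{\bf(Macroscopic evolution of the random walk)}\label{main}
There are continuous functions $D:I\to(0,\infty)$ and $\chi:I\to\R$, independent of $u_0$, such that the quenched law of $\{x^n_t;t\ge0\}$ converges in the Skorohod topology to the law of the solution of
\begin{equation}\label{sde}
dZ_t=\chi\big(u(t,Z_t)\big)\,\partial_xu(t,Z_t)\,dt+\sqrt{2D\big(u(t,Z_t)\big)}\,dB_t,\qquad Z_0=0 .
\end{equation}
The convergence is almost sure, for any joint realization of the environments.
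\end{theorem}

For $u_0\equiv\rho$ this is a quenched invariance principle at zero speed. It comes with a rate: Theorem \ref{homog} places the quenched law of $x_t$ within Wasserstein distance $t^{1/4+o(1)}$ of that of a simple random walk. The coefficient $\chi$ is given by the formula \eqref{kubo}. In the example above, $\chi=2\lambda+o(\lambda)$, so the walk climbs the density gradient.

Next, let $\hat\pi^n_t=n^{-1}\sum_z\xi_{tn^2}(z)\,\delta_{z/n}$ be the empirical measure seen by the walker.

\begin{theorem}{\bf(Hydrodynamic equation for the environment as seen by the walker)}\label{hydro}
The processes $\{\hat\pi^n_t;t\ge0\}$ converge in law to $\{\hat u(t,x)dx;t\ge0\}$, where $\hat u(t,x)=u(t,x+Z_t)$. With $\rho_t=\hat u(t,0)$,
\[
d\hat u=\Big[\big(\gamma+D(\rho_t)\big)\partial_x^2\hat u+\chi(\rho_t)\,\partial_x\hat u(t,0)\,\partial_x\hat u\Big]dt+\sqrt{2D(\rho_t)}\,\partial_x\hat u\,dB_t .
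\]
\end{theorem}

A random hydrodynamic limit of this kind was obtained in \cite{JLS} for a tagged particle in the zero-range process, where the invariant measures are explicit. In our setting they have to be constructed.

\begin{theorem}{\bf(Invariant measures and local replacement lemma)}\label{inv}
\begin{itemize}
\item[i)] For each $\rho\in I$, the process $\xi_t$ has a unique invariant probability measure $\mu_\rho\ll\nu_\rho$, and $\mu_\rho$ is equivalent to $\nu_\rho$. Under $\PP_\rho$, the law of $\xi_t$ is within total variation distance $C_\beta t^{-1/8+\beta}$ of $\mu_\rho$, for every $\beta>0$.
\item[ii)] In the setting of Theorem \ref{main}, for every local function $g$ and every $t>0$,
\[
\lim_{n\to\infty}\E\Big|\int_0^t\Big(g(\xi_{sn^2})-\mu_{u(s,x^n_s)}(g)\Big)ds\Big|=0 .
\]
\end{itemize}
\end{theorem}

\begin{remark}{\bf(What is not covered)}
We do not remove \eqref{small}, and the proof uses that the walk is one-dimensional and nearest-neighbour. The model of \cite{AHR} at its critical density does not satisfy \eqref{sym}. There the drift couples linearly to the density, and we do not determine the order of the fluctuations; see \cite{AT,Hu,CKR} for conjectures. Asymmetric rates of order $1/n$, as in \cite{AFJV}, can be added to \eqref{gen}; see Section \ref{s:weak}.
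\end{remark}

Section \ref{s:ren} contains the proofs, in three steps. \emph{Step 1):} Sections \ref{s:quenched}--\ref{s:step} prove quantitative homogenization in equilibrium. \emph{Step 2):} Section \ref{s:coef} constructs $\mu_\rho$ and $\chi$. \emph{Step 3):} Sections \ref{s:loc} and \ref{s:limit} carry the estimates out of equilibrium and identify the limit. Section \ref{s:gen} adds a weak asymmetry and computes $\chi$ at weak coupling.

\section{The renormalization method}\label{s:ren}

Each argument below has a large parameter $N$, and all times and lengths in it are at most a power of $N$. A quantity is \emph{negligible} if it is $O(N^{-B})$ for every $B$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\lesssim Y$ if $X\le C(\log N)^CY$ up to a negligible term. Constants may depend on $\kappa,r_0,I$ and on auxiliary exponents. In Sections \ref{s:quenched} and \ref{s:excl}, and in Proposition \ref{step}, they do not depend on $\gamma$. The number of jumps of the walk has Poisson tails in every environment. Hence an event of negligible quenched probability contributes negligibly to the moments of the displacement.

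Let $\Pi_{s,t}(x,y)$ be the quenched transition kernel. Let $\Delta$ be the discrete Laplacian, and set
\[
G^a_t=e^{ta\Delta},\qquad \cE^a_{s,t}=\Pi_{s,t}-G^a_{t-s},\qquad a\in[\tfrac1{3\kappa},3\kappa].
\]
For a signed kernel $R$ with $R1=0$, define
\[
\|R\|_x=\sup\{|Rf(x)|:\Lip f\le1\},\qquad \|R\|=\sup_x\|R\|_x .
\]
Finally, let $e(T,a)=\sup_{0\le s\le t\le T}\|\cE^a_{s,t}\|_0$. Our main estimate is the following.

\begin{theorem}{\bf(Quenched homogenization)}\label{homog}
For each $\rho\in I$ there is $D(\rho)\in[\frac1{2\kappa},2\kappa]$ such that, for all $\beta,B>0$ and $t\ge1$,
\[
\PP_\rho\big(e(t,D(\rho))>t^{1/4+\beta}\big)\le Ct^{-B},\qquad C=C(\beta,B,\gamma,\kappa,r_0,I).
\]
\end{theorem}

\subsection{Quenched estimates}\label{s:quenched}

We omit the index $a$ when it is clear. From $\cE_{s,t}=\Pi_{s,r}\cE_{r,t}+\cE_{s,r}G_{t-r}$ and the bound on the rates,
\begin{equation}\label{subadd}
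\|\cE_{s,t}\|\le\|\cE_{s,r}\|+\|\cE_{r,t}\|,\qquad\|\cE_{s,t}\|\le C(t-s).
\end{equation}
With $\partial$ the discrete derivative, we use the standard bounds
\[
\|G_t\|_\infty\le Ct^{-1/2},\qquad\|\partial^iG_t\|_1\le Ct^{-i/2},\qquad\|\partial^iG_t\|_2^2\le Ct^{-i-1/2}.
\]
They give the upper bound in
\begin{equation}\label{rates}
c\,|a-a'|\sqrt t\le\|G^a_t-G^{a'}_t\|\le C|a-a'|\sqrt t,\qquad t\ge1.
\end{equation}
The lower bound follows by testing against $f(x)=|x|$.

\begin{lemma}{\bf(Confinement)}\label{conf}
Let $\tau\ge1$. Suppose that $\|\cE_{s,t}\|_y\le C\sqrt\tau$ for all $0\le s\le t\le\tau$ and $|y-x|\le w$. Then the walk started at $x$ leaves $[x-w,x+w]$ before time $\tau$ with quenched probability at most $C'e^{-cw/\sqrt\tau}$.
\end{lemma}

\begin{proof}
From any such $(s,y)$, the displacement at time $\tau$ exceeds $C_1\sqrt\tau$ with probability at most $1/3$, if $C_1$ is large. By the strong Markov property, the walk reaches distance $3C_1\sqrt\tau$ before time $\tau$ with probability at most $1/2$. Iterate.
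\end{proof}

\begin{lemma}{\bf(Smoothing)}\label{smooth}
Let $\tau\ge1$ and suppose that $\|\cE_{s,s+\tau}\|_x\le\epsilon\sqrt\tau$ for all $x$ in a set $\Lambda$. If $|h|\le1$, there is a function $h'$ on $\Z$ with $\Lip h'\le C/\sqrt\tau$ and $|\Pi_{s,s+\tau}h-h'|\le C\sqrt\epsilon$ on $\Lambda$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi_{s,s+\tau}$. The norm $\|\cE\|_x$ is the $\ell^1$ distance between the distribution functions of $\Pi(x,\cdot)$ and $G_\tau(x,\cdot)$. The atoms of $G_\tau$ are at most $C/\sqrt\tau$. So a difference $d$ between these functions at one point forces an $\ell^1$ distance at least $cd^2\sqrt\tau$, and their uniform distance is at most $C\sqrt\epsilon$.

Let $x<y$ and $z<z'$. Two independent walks going from $x$ to $z'$ and from $y$ to $z$ must meet. Exchanging them at that time gives the Karlin--McGregor inequality \cite{KM}
\[
\Pi(x,z')\Pi(y,z)\le\Pi(x,z)\Pi(y,z').
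\]
Hence $\Pi(x,\cdot)-\Pi(y,\cdot)$ changes sign only once, and its $\ell^1$ norm is twice the uniform distance of the two distribution functions. For $x,y\in\Lambda$ this gives
\[
|\Pi h(x)-\Pi h(y)|\le C|x-y|/\sqrt\tau+C\sqrt\epsilon .
\]
Take $h'(x)=\inf_{y\in\Lambda}\{\Pi h(y)+C|x-y|/\sqrt\tau\}$.
\end{proof}

The next identity expresses the error over a long interval through terms that, except for the first, are quadratic in errors over shorter intervals. Define
\begin{equation}\label{defR}
\begin{aligned}
R^0_\tau(v)&=\Pi_{v,v+\tau}\,\cE_{v+\tau,v+2\tau},\\
R^i_\tau(v)&=\cE_{v,v+\tau}\,\Pi_{v+\tau,v+(i+1)\tau}\,\cE_{v+(i+1)\tau,v+(i+2)\tau},\qquad i=1,2 .
\end{aligned}
\end{equation}
Given $s<t$, write $G_{v,v'}=G_{v'-v}$ and put
\[
J^i_\tau=\frac1\tau\int_\R G_{s,v}\,R^i_\tau(v)\,G_{v+(i+2)\tau,\,t}\,dv .
\]
In this integral every time argument, including those inside $R^i_\tau$, is projected onto $[s,t]$.

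\begin{lemma}{\bf(Multiscale identity)}\label{ident}
If $t-s\le2^kT$, then
\[
\cE_{s,t}=J^0_T+\sum_{j=0}^{k-1}\Big(J^1_{2^jT}+\tfrac12J^2_{2^jT}\Big).
\]
\end{lemma}

\begin{proof}
With the same projection, let
\[
H(\tau)=\int_\R\big[G_{s,v}\Pi_{v,v+\tau}G_{v+\tau,t}-G_{s,t}\big]dv .
\]
Expanding \eqref{defR} and shifting $v$ gives $\tau J^0_\tau=H(2\tau)-H(\tau)$ and
\[
\tau J^i_\tau=H((i+2)\tau)-2H((i+1)\tau)+H(i\tau),\qquad i=1,2 .
\]
Therefore $J^0_{2\tau}-J^0_\tau=J^1_\tau+\frac12J^2_\tau$. For $\tau\ge t-s$ the function $H$ is affine with slope $\cE_{s,t}$, so that $J^0_\tau=\cE_{s,t}$.
\end{proof}

\subsection{Two estimates on the exclusion process}\label{s:excl}

We use the stirring construction: each edge carries a Poisson clock of rate $\gamma$, and each ring exchanges the labels at its endpoints. The statements of this section hold on $\Z$ and on a large discrete circle.

For $\tau\ge1$, set
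\[
w=\sqrt\tau\,\log^2N,\qquad\ell=3\sqrt\gamma\,w .
\]
A \emph{functional of scale $\tau$} is a function $F$ of $\{\eta_s(z):0\le s\le4\tau,\ |z|\le w\}$. We write $F(v,y)$ for its translate by $v$ in time and $y$ in space. It is \emph{odd} if reflecting the trajectory changes its sign. Its \emph{boxed version} is obtained by running the exclusion in $[-\ell,\ell]$, with the same clocks and initial values. W.o.p.\ no label visits both $[-w,w]$ and $\pm\ell$ before time $4\tau$, and then the two versions agree.

Partition space into intervals $Q$ of length $\ell$, and for a function $\psi$ of $y$ let
\[
|\psi|_\ell^2=\sum_Q\Big(\sum_{y\in Q}|\psi(y)|\Big)^2\le\min\big\{\|\psi\|_1^2,\ \ell\|\psi\|_2^2\big\}.
\]

\begin{lemma}{\bf(Concentration)}\label{conc}
Let $F$ be a functional of scale $\tau$ with $|F|\le1$, let $p<\infty$, and let $\psi$, $\psi_v$ be deterministic weights of total mass at most $N^C$.
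\begin{itemize}
\item[i)] If $\eta_0$ has a product law, then $\big\|\sum_y\psi(y)\big(F(0,y)-\E F(0,y)\big)\big\|_{L^p}\lesssim|\psi|_\ell$.
\item[ii)] If $F$ is odd, then under $\PP_\rho$,
\[
\Big\|\int\sum_y\psi_v(y)F(v,y)\,dv\Big\|_{L^p}\lesssim\Big(\tau\int|\psi_v|_\ell^2\,dv\Big)^{1/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may replace $F$ by its boxed version. Split the intervals $Q$ into four classes according to their index modulo $4$. Different intervals in a class use disjoint clocks and initial values, so i) is Hoeffding's inequality.

For ii), let $\bar F(\eta_0)=\E[F\,|\,\eta_0]$. Fix $v\in[0,4\tau)$ and a class. The variables
\[
\sum_{y\in Q}\psi_{v+4k\tau}(y)\,(F-\bar F)(v+4k\tau,y),
\]
ordered first by $k$ and then by $Q$, are martingale differences. Azuma's inequality, followed by integration over $v$ and Cauchy--Schwarz, proves ii) for $F-\bar F$.

The function $\bar F$ depends on $[-\ell,\ell]$ and is odd. So it has mean zero given the number of particles in this box and the configuration outside. The rate-one exclusion in the box has spectral gap at least $c\ell^{-2}$, for any number of particles \cite{Q}. Let $\mathcal D_\ell$ be its Dirichlet form. If $\nu_\rho(h^2)=1$ and $\bar h$ is the corresponding conditional mean of $h$, then
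\begin{equation}\label{gap}
|\nu_\rho(\bar Fh^2)|=|\nu_\rho(\bar F(h^2-\bar h^2))|\le2\|h-\bar h\|_2\le C\ell\,\mathcal D_\ell(h)^{1/2}.
\end{equation}
We sum translates of \eqref{gap}, group them by $Q$ and use Young's inequality. It follows that the exclusion generator plus the potential $\lambda\sum_y\psi_v(y)\bar F\circ\theta^y$ has spectrum bounded above by $C\lambda^2\ell^2\gamma^{-1}|\psi_v|_\ell^2$. By the Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{KL}, the logarithm of the exponential moment of the time integral of this potential is at most the time integral of that quantity. This is a sub-Gaussian estimate, and $\ell^2/\gamma\lesssim\tau$.
\end{proof}

\begin{lemma}{\bf(Few defects)}\label{defects}
Let $K\ge10$ and $1\le T\le N^7$, and consider the stationary exclusion on a circle of $N^{2K}$ sites. Let $\mathcal B$ be an event of probability at most $2N^{-4K}$, determined by $\eta_0$ on $[-N^9,N^9]$ and by the clocks of this box during $[0,T]$. Call $[kT,(k+1)T]$ defective if a translate of $\mathcal B$ by some $(kT,y)$ occurs. For every $B$ there is $m_0$ such that, with probability at least $1-N^{-B}$ for large $N$, the defective intervals starting before time $2N^K$ are covered by $m_0$ intervals of length $2N^{40}$.
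\end{lemma}

\begin{proof}
Fix points $(t_i,y_i)$, $i\le m_0$, with $t_{i+1}-t_i\ge N^{40}$, and let $\mathcal B_i$ be the corresponding translates. Reveal the clocks up to time $t_{i-1}+T$, and the occupation values of the labels that lie in the $j$-th box at time $t_j$ for some $j<i$. This determines $\mathcal B_1,\dots,\mathcal B_{i-1}$, while the other labels still carry independent Bernoulli values.

Let $Y$ be the number of revealed labels in the $i$-th box at time $t_i$, and let $q=\min\{\rho,1-\rho\}$. Given the clocks, the law of the configuration in this box is at most $q^{-Y}\nu_\rho$. By \cite[Proposition VIII.1.7]{Li}, the probability that several given labels all lie in a given set is at most the product of the individual probabilities. There are at most $3m_0N^9$ revealed labels, and each lies in the box with probability at most $CN^{9-20}$. Therefore
\[
\E q^{-Y}\le\exp(Cq^{-1}m_0N^{-2})\le2,\qquad\text{and so}\qquad\PP(\mathcal B_1\cap\dots\cap\mathcal B_{m_0})\le(4N^{-4K})^{m_0}.
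\]
There are at most $(3N^{3K})^{m_0}$ choices of the points. If none of them is realized, a greedy covering gives the claim.
\end{proof}

\subsection{The renormalization step: proof of Theorem \ref{homog}}\label{s:step}

\begin{proposition}\label{step}
Let $K\ge10$ and $B>0$, and let $N$ be large in terms of $K,B,\kappa,r_0,I$. Suppose that $1\le T,\gamma\le N^7$, that $a\in[\frac1{2\kappa},2\kappa]$, and that
\begin{equation}\label{hyp}
\PP_\rho\big(e(T,a)>\sqrt T/N\big)\le N^{-4K}.
\end{equation}
Then for every $T'\in[T,N^K]$ there is $a'$ with $|a'-a|\le N^{-1/2}$ and
\[
\PP_\rho\big(e(T',a')>N^{60}\,T'^{1/4}\big)\le N^{-B}.
\]
\end{proposition}

\begin{proof}
We replace the environment by the periodic extension of the exclusion on a circle of $N^{2K}$ sites. W.o.p.\ the two agree on $[-N^{K+1},N^{K+1}]$ up to time $2N^K$, so this changes $e$ negligibly.

\medskip\noindent\emph{Clean intervals.}
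Let $\mathcal B$ be the event that $e(T,a)$, computed for the exclusion run in $[-N^9,N^9]$, exceeds $2\sqrt T/N$. W.o.p.\ this quantity and all its translates differ negligibly from the true ones. Hence Lemma \ref{defects} applies. Call a subinterval of $[0,2N^K]$ \emph{clean} if it is covered by non-defective intervals. By \eqref{subadd}, w.o.p.\ every clean $[s,t]$ with $t-s\le T$ satisfies $\|\cE^a_{s,t}\|\le6\sqrt T/N$. Also, $[0,2N^K]$ itself is clean with probability at least $1-N^{-1}$.

Set $\tau_j=2^jT$ and
\[
\epsilon_j=N^{-3/4}\min\{2^{-j/56},\ \gamma^82^{-j/4}\},\qquad\varphi(j)=\min\{1,\gamma2^{-j}\}^{1/4}.
\]
We will use that, for $j<k$,
\begin{equation}\label{arith}
N^{-15/16}\varphi(k)\le N^{-1/16}\epsilon_k,\qquad\epsilon_j^{3/2}\varphi(k-j)\le N^{-1/4}\epsilon_k .
\end{equation}
For the first term in the minimum defining $\epsilon_k$, use $\varphi(j)\le N^{1/8}2^{-j/56}$. For the second, use $\varphi(j)\le\gamma^{1/4}2^{-j/4}$ and $\epsilon_j^{3/2}2^{j/4}\gamma^{1/4}\le N^{-9/8}\gamma^8$. The last bound is immediate if $2^j\le\gamma^{28}$, and otherwise follows from $\epsilon_j^{1/2}\le N^{-3/8}\gamma^{-1/4}$.

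We claim that there are deterministic numbers $a_0=a,a_1,\dots$ with
\begin{equation}\label{ak}
|a_k-a_{k-1}|\le C\epsilon_k,\qquad|a_k-a|\le N^{-15/16},
\end{equation}
such that w.o.p., for all $k$ with $\tau_k\le2N^K$,
\begin{equation}\label{claim}
\|\cE^{a_k}_{s,t}\|\le\epsilon_k\sqrt{\tau_k}\qquad\text{for every clean $[s,t]$ with $t-s\le\tau_k$.}
\end{equation}
This holds for $k=0$. Assume it below $k$, and take $a_{k-1}$ as the reference rate in $G$, $\cE$ and $R$. The $\epsilon_j$ decrease geometrically. So for $j<k$, on clean intervals of length at most $\tau_j$, we have $\|\cE\|\le C\epsilon_j\sqrt{\tau_j}$. For $j=0$, the second bound in \eqref{ak} improves this to $CN^{-15/16}\sqrt T$.

\medskip\noindent\emph{One term of the identity.}
Fix a clean $[s,t]$ with $t-s\le\tau_k$, and a term $J^i_\tau$ of Lemma \ref{ident}, with $\tau=\tau_j$. Then
\begin{equation}\label{Rbound}
\|R^i_\tau(v)\|\le\sigma\sqrt\tau,\qquad
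\sigma=\begin{cases}CN^{-15/16},&i=0,\\ C\epsilon_j^{3/2},&i=1,2.\end{cases}
\end{equation}
Indeed, for $i=1,2$, the right factor $\cE$ maps a $1$-Lipschitz function to a function bounded by $C\epsilon_j\sqrt\tau$. By Lemma \ref{smooth}, the remaining factors $\cE\Pi$ reduce this bound by $C\sqrt{\epsilon_j}$. The projection onto $[s,t]$ does no harm: either one factor $\cE$ vanishes, or the middle interval is intact.

Define functionals of scale $\tau$ by
\[
b=\sum_zR^i_\tau(0)(0,z)\,z,\qquad d=\tfrac12\sum_zR^i_\tau(0)(0,z)\,z^2,
\]
computed with the environment set to zero outside $[-w,w]$, and truncated so that $|b|\le2\sigma\sqrt\tau$ and $|d|\le2\sigma\sqrt\tau\,w$. By \eqref{sym}, $b$ is odd. By Lemma \ref{conf} and \eqref{Rbound}, on clean intervals these modifications have a negligible effect.

Let $\Lip f\le1$, $t'=t-(i+2)\tau$ and $U=[s+\tau,t'-\tau]$. The times $v\notin U$ contribute at most $C\sigma\sqrt\tau$ to $J^i_\tau f$. For $v\in U$ put $g_v=G_{t'-v}f$, so that $\|\partial^3g_v\|_\infty\le C/(t'-v)$. With $\nabla$ the centred difference, a Taylor expansion on $[y-w,y+w]$ gives
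\[
\big|R^i_\tau(v)g_v(y)-b(v,y)\nabla g_v(y)-d(v,y)\Delta g_v(y)\big|\lesssim\frac{\sigma\sqrt\tau\,w^2}{t'-v}.
\]
This remainder contributes $\lesssim\sigma\sqrt\tau$ to $J^i_\tau f$. Replacing $d$ by its mean produces the term $\tau^{-1}\E[d]\,|U|\,\Delta G_{t'-s}f$, which differs from $\tau^{-1}\E[d]\,(t-s)\Delta G_{t-s}f$ by $\lesssim\sigma\sqrt\tau$. What is left, at a point $x$, is bounded for all $f$ simultaneously by $\sum_z(|S(z)|+|S'(z)|)$, where
\begin{align*}
S(z)&=\frac1\tau\int_U\sum_yG_{v-s}(x,y)\,b(v,y)\,G_{t'-v}(y,z)\,dv,\\
S'(z)&=\frac1\tau\int_U\sum_yG_{v-s}(x,y)\,\big(d(v,y)-\E d\big)\,\partial G_{t'-v}(y,z)\,dv .
\end{align*}
These sums are defined whether or not $[s,t]$ is clean. We estimate them in two ways.

First, apply Lemma \ref{conc} ii) to $S(z)$, with $|\psi_v|_\ell\le\|\psi_v\|_1=G_{t'-s}(x,z)$. For $S'$, use only the bound on $d$ and $\|\partial G_{t'-v}\|_1\le C(t'-v)^{-1/2}$. This gives
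\[
\sum_z\big(\|S(z)\|_{L^p}+\|S'(z)\|_{L^p}\big)\lesssim\sigma\sqrt{\tau_k}.
\]
Second, use $|\psi_v|^2_\ell\le\ell\|\psi_v\|_2^2$. Only the sites with $|z-x|\le\sqrt{\tau_k}\log^2N$ matter. By Cauchy--Schwarz in $z$, parts ii) and i) of Lemma \ref{conc} give respectively
\begin{align*}
\sum_z\|S(z)\|_{L^p}&\lesssim\sigma\,\tau_k^{1/4}\ell^{1/2}\Big(\int_U(v-s)^{-1/2}(t'-v)^{-1/2}dv\Big)^{1/2},\\
\sum_z\|S'(z)\|_{L^p}&\lesssim\sigma\,\tau_k^{1/4}\ell^{1/2}\int_U(v-s)^{-1/4}(t'-v)^{-3/4}dv .
\end{align*}
Both integrals are bounded, and $\tau_k^{1/4}\ell^{1/2}\lesssim(\gamma2^{j-k})^{1/4}\sqrt{\tau_k}$. The better of the two estimates is thus $\sigma\varphi(k-j)\sqrt{\tau_k}$, which also dominates $\sigma\sqrt\tau$.

Since $p$ is arbitrary, we may take a union bound over $x$ in the circle and over $(s,t)$ in a net of polynomially small mesh. The sums are Lipschitz in $(s,t)$ with a polynomial constant. So w.o.p., for all clean $[s,t]$ of length at most $\tau_k$,
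\begin{equation}\label{oneterm}
\big\|J^i_\tau-\tau^{-1}\E[d]\,(t-s)\Delta G_{t-s}\big\|\le N^{1/100}\sigma\,\varphi(k-j)\sqrt{\tau_k}.
\end{equation}

\medskip\noindent\emph{The new rate.}
Let $m$ be the sum of the numbers $\tau^{-1}\E[d]$ over the $O(\log N)$ terms of Lemma \ref{ident}, with their weights. By \eqref{oneterm} and \eqref{arith},
\begin{equation}\label{almost}
\big\|\cE_{s,t}-m(t-s)\Delta G_{t-s}\big\|\le N^{-1/25}\epsilon_k\sqrt{\tau_k}.
\end{equation}
With positive probability $[0,\tau_k]$ is clean and \eqref{almost} holds. On this event $\|\cE_{0,\tau_k}\|\le2\epsilon_{k-1}\sqrt{\tau_{k-1}}$ by \eqref{subadd}. Testing \eqref{almost} against $f(x)=|x|$ shows that the deterministic number $m$ satisfies $|m|\le C\epsilon_k$. Put $a_k=a_{k-1}+m$. Since
\[
\|G^{a_k}_r-G_r-mr\Delta G_r\|\le Cm^2\sqrt r,
\]
\eqref{almost} implies \eqref{claim}.

It remains to check the second bound in \eqref{ak}. The terms with $i\ge1$ contribute $\lesssim N^{-9/8}$ to $m$. For $i=0$, write $\cE=\cE^a+(G^a_T-G_T)$ in $R^0_T$. If $[0,2T]$ is clean, we get $|T^{-1}d-(a-a_{k-1})|\lesssim N^{-1}$, and the complementary event has probability at most $N^{-1}$. Hence $|a_k-a|\lesssim N^{-1}$. The claim is proved.

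\medskip\noindent\emph{Conclusion.}
Let $k$ be minimal with $\tau_k\ge T'$, and let $a'=a_k$. By Lemma \ref{defects}, outside an event of probability $N^{-B-1}$, every subinterval of $[0,T']$ splits into at most $m_0+1$ clean intervals and $m_0$ intervals of length at most $2N^{40}$. By \eqref{subadd} and \eqref{claim},
\[
e(T',a')\le(m_0+1)\gamma^8T^{1/4}\tau_k^{1/4}+Cm_0N^{40}\le N^{59}T'^{1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
Take $K=560$, $B=320K$, a large $N_0$, and $\delta_0=\frac12N_0^{-8}$. We first verify \eqref{hyp} with $T=1$, $a=\nu_\rho(c_{\pm1})$ and $N=\max\{N_0,\gamma^{1/7}\}$. If $A_r$ is the quenched generator of the walk at time $r$, then
\begin{equation}\label{duhamel}
\cE_{s,t}=\int_s^t\Pi_{s,r}(A_r-a\Delta)G_{t-r}\,dr .
\end{equation}
If $\gamma\le N_0^7$, then \eqref{small} and \eqref{duhamel} give $e(1,a)\le1/N_0$ in every environment.

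If $\gamma>N_0^7$, integrate \eqref{duhamel} by parts in time. Since $A_r$ and $\Delta$ are bounded, up to a negligible term,
\[
e(1,a)\le C\max_{\pm}\ \sup_{|y|\le\gamma,\ r\le1}\Big|\int_0^r\big(c_{\pm1}(\theta^y\eta_v)-a\big)dv\Big| .
\]
Let $c^l$ be the conditional mean of $c_{\pm1}$ given the number of particles in $[-l,l]$, with $l=\lfloor\gamma^{1/3}\rfloor$. The argument following \eqref{gap} bounds the time integral of $c_{\pm1}-c^l$ in $L^p$ by $C_pl/\sqrt\gamma$. By exchangeability, $c^l$ is also the conditional mean of the average of the translates of $c_{\pm1}$ supported in $[-l,l]$. Hence $\|c^l-a\|_{L^p}\le C_pl^{-1/2}$. Both bounds are of order $\gamma^{-1/6}$. A union bound over $y$ and a net of times gives \eqref{hyp}.

With $T'=N^{560}$ and $N'=N^{80}$ we have $T'=N'^7$ and $N^{60}T'^{1/4}=\sqrt{T'}/N'$. So Proposition \ref{step} reproduces \eqref{hyp} for $(T',N',a')$. We iterate and obtain $(T_i,N_i)$ with $N_{i+1}=N_i^{80}$. The rates stay in $[\frac1{2\kappa},2\kappa]$ because $\sum_iN_i^{-1/2}$ is small. As $B$ is arbitrary in the proposition, the probability in \eqref{hyp} is in fact negligible as $i\to\infty$.

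Given a small $\beta$ and a large $t$, let $i$ be maximal with $N_i^{60}\le t^{\beta/2}$. Then $T_i\le t\le N_i^{K'}$ with $K'=K'(\beta)$. The proposition, used with $K'$, gives a rate $a(t)$ such that $e(t,a(t))\le t^{1/4+\beta/2}$ w.o.p. By \eqref{rates}, $|a(t)-a(t')|\le Ct^{-1/4+\beta/2}$ for $t\le t'\le2t$. So $a(t)$ converges at this speed to a limit $D(\rho)$, which by \eqref{rates} does not depend on $\beta$. The theorem follows.
\end{proof}

From now on $\gamma$ is fixed, and constants may depend on it.

\begin{corollary}\label{local}
Let $N^c\le\tau\le N^C$, and let $\eta_0$ have a product law with marginals $\rho+\delta_z$, where $\sum_{|z|\le\ell}\delta_z^2\le1$. Then w.o.p.\ $\|\cE^{D(\rho)}_{0,\tau}\|_0\le\tau^{1/4+\beta}$, and the walk stays in $[-w/4,w/4]$ up to time $\tau$ except with negligible quenched probability. Moreover, $D$ is H\"older continuous with exponent $1/2$.
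\end{corollary}

\begin{proof}
Under $\PP_\rho$ the first statement follows from Theorem \ref{homog} and Lemma \ref{conf}. Since the walk is confined, both properties can be read from the exclusion run in $[-\ell,\ell]$, up to negligible errors. On this box the new initial law has a density with respect to $\nu_\rho$, whose squared $L^2$ norm is $\prod_z\big(1+\delta_z^2/(\rho(1-\rho))\big)\le C$. Cauchy--Schwarz transfers the statement.

Taking $\delta_z=\rho'-\rho$ with $|\rho'-\rho|\le\tau^{-1/3}$ and using \eqref{rates}, we get $|D(\rho')-D(\rho)|\le C\tau^{-1/4+\beta}$.
\end{proof}

\subsection{The invariant measures and the drift coefficient}\label{s:coef}

In this section the reference rate is $D(\rho)$.

\begin{proof}[Proof of Theorem \ref{inv} i)]
Let $\mu_{\rho,t}$ be the law of $\xi_t$ under $\PP_\rho$. For a measurable $g$ with $|g|\le1$, write $g_t(y)=g(\theta^y\eta_t)$. The environment is stationary in space and time, so for $0\le r\le t$,
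\[
\mu_{\rho,t+r}(g)-\mu_{\rho,t}(g)=\E_\rho\big[\cE_{0,r}\Pi_{r,r+t}\,g_{r+t}(0)\big].
\]
By Theorem \ref{homog} and Lemma \ref{smooth} with $\Lambda=[-t^2,t^2]$, this is at most $Ct^{-1/8+\beta}$, uniformly in $g$ and $\rho$. Hence $\mu_{\rho,t}$ converges in total variation, at the stated rate, to an invariant measure $\mu_\rho$. Since $\mu_{\rho,t}\le\sum_y\nu_\rho\circ\theta^{-y}$, we have $\mu_\rho\ll\nu_\rho$.

Let $p\,d\nu_\rho$ be any invariant probability measure. The walk stays still up to time $t$ with quenched probability at least $e^{-2\kappa t}$. Therefore the exclusion cannot go from $\{p>0\}$ to $\{p=0\}$. As $\nu_\rho$ is ergodic for the exclusion, $p>0$ almost everywhere. Finally, the positive part of the difference of two invariant measures is invariant, which gives uniqueness.
\end{proof}

Since the convergence is uniform in $\rho$, the map $\rho\mapsto\mu_\rho(g)$ is continuous for local $g$.

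Let $\id(z)=z$. For a function $F$ of the trajectory of the environment, set
\[
\cM_\rho(F)=\frac1{\rho(1-\rho)}\sum_zz\operatorname{Cov}_\rho\big(F,\eta_0(z)\big),\qquad\Gamma_\rho(t)=\cM_\rho\big(\Pi_{0,t}\,\id(0)\big).
\]
We only apply $\cM_\rho$ to quenched mean displacements over times at most $4\tau$. For these the series converges exponentially beyond $|z|=\tau^2$, by finite speed of propagation, and $\Gamma_\rho(t)$ is continuous in $\rho$.

\begin{lemma}\label{chi}
Let $\chi_\tau(\rho)=\tau^{-1}(\Gamma_\rho(2\tau)-\Gamma_\rho(\tau))$. Then $|\chi_{2\tau}-\chi_\tau|\le C\tau^{-1/10}$ on $I$. In particular the limit
\begin{equation}\label{kubo}
\chi(\rho)=\lim_{j\to\infty}\chi_{2^j}(\rho)=\lim_{j\to\infty}\frac{2^{-j}}{\rho(1-\rho)}\sum_zz\operatorname{Cov}_\rho\big(x_{2^j},\eta_0(z)\big)
\end{equation}
exists and is continuous.
\end{lemma}

\begin{proof}
By reversibility, $\E_\rho[\eta_0(z)\,|\,\eta_v]=(e^{v\gamma\Delta}\eta_v)(z)$, and $e^{v\gamma\Delta}$ preserves linear functions. So $\cM_\rho$ is invariant under time shifts of $F$. It is also invariant under averaging of space shifts against a symmetric kernel. Hence $\cM_\rho(R^i_\tau(0)\id(0))$ is the second difference of $\Gamma_\rho$ at the points $i\tau,(i+1)\tau,(i+2)\tau$, for $i=1,2$, whatever the reference rate. As in Lemma \ref{ident},
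\begin{equation}\label{chidiff}
\chi_{2\tau}-\chi_\tau=\tau^{-1}\cM_\rho(F),\qquad F=\big(R^1_\tau(0)+\tfrac12R^2_\tau(0)\big)\id(0).
\end{equation}
By Theorem \ref{homog} and Lemma \ref{smooth}, $\|F\|_{L^2}\le C\tau^{1/8+2\beta}$. By Lemma \ref{conf}, $F$ differs negligibly in $L^2$ from a boxed functional. Bessel's inequality gives $|\cM_\rho(F)|\lesssim\ell^{3/2}\|F\|_{L^2}\lesssim\tau^{7/8+2\beta}$.
\end{proof}

\subsection{Local equilibrium}\label{s:loc}

From now on $N=n$. Fix a macroscopic time horizon $t_0$, and let $\nu^n_s$ be the product measure with marginals $u(s/n^2,z/n)$. A relative entropy bound would not preserve overwhelming probabilities, so we need a bound in $L^q$. The proof combines the main estimate of Jara and Menezes \cite{JM2} with a time-dependent exponent as in \cite{Gr}.

\begin{lemma}\label{transfer}
Let $s\le t_0n^2$. Consider events determined by $\eta_s$ on $[-n\log n,n\log n]$ and by the clocks after time $s$. If they hold w.o.p.\ when $\eta_s\sim\nu^n_s$, then they hold w.o.p.\ for the process of Theorem \ref{main}, uniformly in $s$.
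\end{lemma}

\begin{proof}
Reflect the initial profile at $\pm2n\log n$ to obtain a process on a circle of $O(n\log n)$ sites. W.o.p.\ it agrees with the original one on the window of interest up to time $t_0n^2$. Let $u_z(t)\in I$ be its mean profile, which solves the discrete heat equation. Let $\nu_t$ be the corresponding product measure, and $f_t$ the density of the law of $\eta_t$ with respect to $\nu_t$. On the window, $u_z(s)=u(s/n^2,z/n)+O(1/n)$, so $\nu_s\le n^C\nu^n_s$ there. By H\"older's inequality it suffices to prove $\|f_s\|_{L^q(\nu_s)}\le n^C$ for some fixed $q>1$.

Write $\nu=\nu_t$, and set
\[
\delta_z=u_{z+1}-u_z=O(1/n),\qquad\omega_z=\frac{\eta(z)-u_z}{u_z(1-u_z)},\qquad\mathcal D(h)=\sum_z\nu\big((h(\eta^{z,z+1})-h(\eta))^2\big).
\]
Checking the four values of $(\eta(z),\eta(z+1))$ gives two identities:
\begin{gather}
\nu(\eta^{z,z+1})/\nu(\eta)-1=\delta_z\big(\omega_z-\omega_{z+1}-\delta_z\omega_z\omega_{z+1}\big),\label{id1}\\
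\nu\big((\omega_z-\omega_{z+1}-\delta_z\omega_z\omega_{z+1})g\big)=\nu\big(g^{10}-g^{01}\big),\label{id2}
\end{gather}
where $g^{ab}$ is $g$ with these two coordinates set to $a,b$. For $1<q\le2$ and $a,b\ge0$, the weighted arithmetic--geometric mean inequality gives
\[
qa(b^{q-1}-a^{q-1})\le(q-1)\big[b^q-a^q-(b^{q/2}-a^{q/2})^2\big].
\]
Let $q=q(t)$ and $h^2=f_t^q/\nu(f_t^q)$. The linear terms in \eqref{id1} cancel against $\partial_t\log\nu_t$, and we obtain
\begin{equation}\label{dq}
\frac d{dt}\log\|f_t\|_q\le\frac{q'}{q^2}\,\nu(h^2\log h^2)+\frac{\gamma(q-1)}q\Big[-\sum_z\delta_z^2\,\nu(\omega_z\omega_{z+1}h^2)-\mathcal D(h)\Big].
\end{equation}

Put $A_z=(n\delta_z)^2$, $Y_y=\sum_{i=1}^{n-1}(1-i/n)A_{y-i}\omega_{y-i}$ and $Y'_y=\sum_{i=1}^nA_{y-i}\omega_{y-i}$. Summation by parts gives
\[
\sum_zA_z\omega_z\omega_{z+1}=\sum_yY_y(\omega_y-\omega_{y+1})+\frac1n\sum_yY'_y\omega_y .
\]
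Apply \eqref{id2} at the edge $\{y,y+1\}$ with $g=Y_yh^2$, and then Young's inequality. The bracket in \eqref{dq} is then at most $n^{-2}\nu(Wh^2)$, where
\[
W=\frac C{n^2}\sum_yY_y^2-\frac1n\sum_yY'_y\,\omega_y-\frac1n\sum_yY_y\,n\delta_y\,\omega_y\omega_{y+1}.
\]
We claim that $\nu(e^{cW})\le n^C$ for a small $c>0$. By Hoeffding's inequality, $Y_y^2/n$ and $Y_y'^2/n$ have bounded exponential moments, and at distance greater than $n$ they are independent. Splitting the sites into $O(n)$ classes of $O(\log n)$ independent terms and using H\"older's inequality, we get
\[
\nu\Big(\exp\Big\{cn^{-2}\sum_y(Y_y^2+Y_y'^2)\Big\}\Big)\le n^C .
\]
On each half of the circle, the other two sums in $W$ are martingale transforms of the form $\sum_yY_y\zeta_y$, with bounded centred $\zeta_y$. For these, $\nu(e^{\lambda\sum Y_y\zeta_y})^2\le\nu(e^{C\lambda^2\sum Y_y^2})$, and we take $|\lambda|=c/n$. This proves the claim.

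By the entropy inequality, $\nu(Wh^2)\le C\nu(h^2\log h^2)+C\log n$. Choose $q(t)=1+e^{-C't/n^2}$ with $C'$ large. The entropy terms in \eqref{dq} then have a non-positive sum, and the derivative is at most $Cn^{-2}\log n$. Since $f_0=1$, the lemma follows.
\end{proof}

\subsection{Characterization of the limit: proofs of Theorems \ref{main}, \ref{hydro} and \ref{inv} ii)}\label{s:limit}

Let $\alpha=1/100$ and $\beta=\alpha/20$. Let $\tau$ be the power of $2$ in $[n^{4/3-\alpha},2n^{4/3-\alpha})$, and let $M=\lfloor n^{4\alpha}\rfloor$. With this choice the profile is flat on a box of size $\ell$, in the sense that
\[
\zeta^2:=\ell^3/n^2\lesssim n^{-3\alpha/2}.
\]
Fix $s\le t_0n^2$ and $|x|\le\frac12n\log n$. Put $\rho=u(s/n^2,x/n)$, $s_k=s+k\tau$ and $\Lambda=[x-Mw,x+Mw]$, and use the reference rate $D(\rho)$. All estimates below are uniform in $(s,x)$.

We apply Corollary \ref{local} and Lemma \ref{transfer} at every $(s_k,y)$ with $k\le M$ and $y\in\Lambda$, each time with the local value of $u$. That value differs from $\rho$ by $\lesssim M\sqrt\tau/n$. By the H\"older continuity of $D$, w.o.p.\ we have, for all these points,
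\begin{equation}\label{slab}
\|\cE_{s_k,s_{k+1}}\|_y\le n^{-1/7}\sqrt\tau,\qquad|v_k(y)|\le\tau^{1/4+\beta},
\end{equation}
where $v_k=\Pi_{s_k,s_{k+1}}\id-\id$ is the quenched drift. Moreover, up to time $s_M$ the walk from $(s,x)$ stays within distance $Mw/4=o(n)$ of $x$, except with negligible quenched probability. Telescoping as in \eqref{subadd},
\begin{equation}\label{tele}
\|\cE_{s,s_k}\|_x\le CMn^{-1/7}\sqrt\tau,\qquad k\le M.
\end{equation}

\medskip\noindent\emph{The variance.}
The function $(z-x)^2$ is $2Mw$-Lipschitz on $\Lambda$, and $Mn^{-1/7}\log^2n\to0$. So \eqref{tele} gives
\begin{equation}\label{var}
\sum_z\Pi_{s,s_M}(x,z)(z-x)^2=M\tau\,\big(2D(\rho)+o(1)\big).
\end{equation}

\medskip\noindent\emph{An averaging estimate.}
Let $F_k$ be either $\tau^{-1/4-\beta}v_k$, or $y\mapsto g(\theta^y\eta_{s_k})$ for a local $g$ with $|g|\le1$. Let $h_k=\Pi_{s_{k-1},s_k}F_k$. On the middle half of $\Lambda$, the value $h_k(y)$ differs negligibly from a translate of a boxed functional bounded by $1$. Let $\bar h_k(y)$ be the mean of this translate when $\eta_{s_{k-1}}\sim\nu^n_{s_{k-1}}$.

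By Lemma \ref{smooth}, \eqref{slab} and \eqref{tele}, replacing $\Pi_{s,s_{k-1}}h_k(x)$ by $G_{(k-1)\tau}h_k(x)$ costs at most $Cn^{-1/14}$. For $k\ge2$ we have $|G_{(k-1)\tau}(x,\cdot)|_\ell\lesssim k^{-1/4}$. Lemmas \ref{conc} i) and \ref{transfer} then show that w.o.p.
\begin{equation}\label{avg}
\big|\Pi_{s,s_k}F_k(x)-G_{(k-1)\tau}\bar h_k(x)\big|\le n^\beta k^{-1/4},\qquad2\le k\le M .
\end{equation}

To compute $\bar h_k(y)$, let $\rho'$ and $u'$ be the values of $u$ and $\partial_xu$ at $(s_{k-1}/n^2,y/n)$. The marginal of $\nu^n_{s_{k-1}}$ at $y+z$ is $\rho'+\delta_z$, with $\delta_z=zu'/n+O(z^2/n^2)$. On the box, its density with respect to $\nu_{\rho'}$ equals
\begin{equation}\label{dens}
1+\sum_{|z|\le\ell}\delta_z\,\frac{\eta(y+z)-\rho'}{\rho'(1-\rho')}+O_{L^2}(\zeta^2).
\end{equation}

\medskip\noindent\emph{The drift.}
Take $F_k=\tau^{-1/4-\beta}v_k$. The functional is then odd, so the constant term in \eqref{dens} contributes nothing. The linear term is given by $\cM_{\rho'}$, since $\Pi_{0,\tau}(\Pi_{\tau,2\tau}\id-\id)=\Pi_{0,2\tau}\id-\Pi_{0,\tau}\id$. Using $\tau^{1/4}\zeta\lesssim\tau/n$ and Lemma \ref{chi},
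\begin{align}
\tau^{1/4+\beta}\,\bar h_k(y)&=\frac\tau n\,\chi_\tau(\rho')\,u'+O\big(\tau^{1/4+\beta}(\zeta^2+\zeta\ell/n)\big)\notag\\
&=\frac\tau n\big(\chi(\rho)\,\partial_xu(s/n^2,x/n)+o(1)\big).\label{mean}
\end{align}
The mean displacement over $[s,s_M]$ is $\sum_{k<M}\Pi_{s,s_k}v_k(x)$. The terms $k=0,1$ and the errors in \eqref{avg} add up to at most
\[
Cn^\beta M^{3/4}\tau^{1/4+\beta}\le Cn^{3\beta-\alpha/4}\,\frac{M\tau}n=o\Big(\frac{M\tau}n\Big).
\]
Hence w.o.p.
\begin{equation}\label{drift}
\sum_z\Pi_{s,s_M}(x,z)(z-x)=\frac{M\tau}n\big(\chi(\rho)\,\partial_xu(s/n^2,x/n)+o(1)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
By Borel--Cantelli, almost surely for all large $n$, the confinement, \eqref{var} and \eqref{drift} hold at all multiples $s\le t_0n^2$ of $M\tau$ and all $|x|\le\frac12n\log n$. Given the environment, $x^n$ observed at these times is a Markov chain. Its infinitesimal mean and variance converge locally uniformly to those of \eqref{sde}, and its jumps vanish in the limit.

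The coefficients of \eqref{sde} are bounded and continuous, and $D\ge1/(2\kappa)$. So its martingale problem is well posed \cite[Theorem 7.2.1]{SV}. These are the hypotheses of the convergence theorem for Markov chains \cite[Theorem 11.2.3]{SV}, with time as an extra coordinate. The confinement also controls the walk between observation times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hydro}]
The empirical measure of $\eta_{tn^2}$ converges in probability to $u(t,x)dx$, locally uniformly in time \cite{KL}. The measure $\hat\pi^n_t$ is its translate by $x^n_t$, so the convergence follows from Theorem \ref{main}. The equation is It\^o's formula for $u(t,x+Z_t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv} ii)]
Take $F_M(y)=g(\theta^y\eta_{s_M})$. By \eqref{dens}, $\bar h_M(y)=\mu_{\rho',\tau}(g)+o(1)=\mu_\rho(g)+o(1)$. So by \eqref{avg}, w.o.p.\ $\Pi_{s,s_M}F_M(x)=\mu_\rho(g)+o(1)$ for all $|x|\le\frac12n\log n$.

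In other words, the conditional mean of $g(\xi_{s+M\tau})$, given the whole environment and the walk up to time $s$, is $\mu_{u(s/n^2,x_s/n)}(g)+o(1)$ in probability. The differences between $g(\xi_{s+M\tau})$ and these conditional means are bounded, and orthogonal for values of $s$ more than $M\tau$ apart. Since $M\tau=o(n^2)$, their time average vanishes in $L^2$.
\end{proof}

\section{Generalizations}\label{s:gen}

We now add an asymmetry of the size considered in \cite{AFJV}, and we check that the drift in \eqref{sde} does not vanish in general.

\subsection{Weakly asymmetric jump rates}\label{s:weak}

Let $r_{\pm1}$ be arbitrary local functions. Along the walk \eqref{gen}, let $\mathcal N_t$ be the martingale obtained by adding $(r_y/c_y)(\xi_{s-})$ at each jump in direction $y$ and subtracting $\int_0^t(r_{+1}+r_{-1})(\xi_s)ds$. Put $\Upsilon_\rho(t)=\E_\rho[x_t\mathcal N_t]$.

\begin{theorem}
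The limit $V(\rho)=\lim_j2^{-j}\Upsilon_\rho(2^j)$ exists and is continuous on $I$. For the rates $c_{\pm1}+n^{-1}r_{\pm1}$, Theorem \ref{main} holds with the additional drift $V(u(t,Z_t))\,dt$ in \eqref{sde}.
\end{theorem}

For constant $c_{\pm1}$ we get $V(\rho)=\nu_\rho(r_{+1}-r_{-1})$, which is the vector field of the ordinary differential equation in \cite{AFJV}.

\begin{proof}
Consider the rates $c+\lambda r$ up to time $4\tau$, with $0<\lambda\le\tau^{-3/4}$. The quenched Girsanov density $\mathcal Z$ solves $d\mathcal Z=\lambda\mathcal Z_-\,d\mathcal N$. In every environment,
\begin{equation}\label{girs}
\|\mathcal Z-1\|_{L^2}\le C\lambda\sqrt\tau\le C\tau^{-1/4},\qquad\|\mathcal Z-1-\lambda\mathcal N\|_{L^2}\le C\lambda^2\tau .
\end{equation}
So the bounds of Theorem \ref{homog} and Corollary \ref{local} at time scale $\tau$ persist for the perturbed walk. Lemma \ref{smooth} applies to it as well.

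In equilibrium, the second differences with step $\tau$ of its mean position are the expectations of $R^i_\tau(0)\id(0)$. They are therefore $O(\tau^{1/8+2\beta})$. On the other hand, by \eqref{girs} and $\E_\rho x_t=0$, its mean position at time $t\le4\tau$ is $\lambda\Upsilon_\rho(t)+O(\lambda^2\tau^{3/2+\beta})$. Taking $\lambda=\tau^{-3/4}$, the second differences of $\Upsilon_\rho$ are $O(\tau^{7/8+2\beta})$. As in Lemma \ref{chi}, $\tau^{-1}(\Upsilon_\rho(2\tau)-\Upsilon_\rho(\tau))$ converges uniformly along powers of $2$, to a continuous limit $V$.

Now take $\lambda=1/n$, which is at most $\tau^{-3/4}$ for the $\tau$ of Section \ref{s:limit}. That section is unchanged except for \eqref{mean}. By \eqref{girs} and \eqref{dens}, its left-hand side gains the term
\[
n^{-1}\big(\Upsilon_{\rho'}(2\tau)-\Upsilon_{\rho'}(\tau)\big)+O\big(n^{-1}\tau^{1+\beta}\zeta+n^{-2}\tau^{3/2+\beta}\big)=\frac\tau n\big(V(\rho)+o(1)\big).\qedhere
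\]
\end{proof}

\subsection{The drift coefficient at weak coupling}

\begin{proposition}
Fix $\gamma$, and let $c_{\pm1}=1+\lambda g_{\pm1}$ satisfy \eqref{sym}. As $\lambda\downarrow0$,
\[
\chi(\rho)=\frac\lambda{\rho(1-\rho)}\sum_zz\operatorname{Cov}_{\nu_\rho}\big(g_{+1}-g_{-1},\eta(z)\big)+o(\lambda).
\]
In particular, $\chi=2\lambda+o(\lambda)$ for $c_{\pm1}=1+\lambda\eta(\pm1)$.
\end{proposition}

\begin{proof}
By \eqref{duhamel}, the hypothesis \eqref{hyp} holds in every environment with $T=a=1$ and $N=c/\lambda$, and all intervals are clean. Take $K=20$. By \eqref{Rbound}, w.o.p.\ $\|R^i_\tau\|\le CN^{-9/8}\tau^{1/8}$ for $i=1,2$ and all powers of two $\tau\le N^{19}$. For these $\tau$, \eqref{chidiff} and Bessel's inequality give $|\chi_{2\tau}-\chi_\tau|\lesssim N^{-9/8}$. By Lemma \ref{chi}, whose constant is uniform in $\lambda$, the larger $\tau$ contribute $O(N^{-19/10})$ in total. Thus $\chi=\chi_1+o(\lambda)$.

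Finally, the quenched mean of $x_2-x_1$ is
\[
\lambda\int_1^2\sum_y\Pi_{0,s}(0,y)\,(g_{+1}-g_{-1})(\theta^y\eta_s)\,ds .
\]
Replacing $\Pi_{0,s}$ by $G^1_s$ changes it by $O(\lambda^2)$, and changes $\cM_\rho$ of it by $\lesssim\lambda^2$. The invariance properties of $\cM_\rho$ then give the stated value.
\end{proof}

\end{document}
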